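# A proof of Norton's conjecture on replicable functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every replicable formal series $q^{-1}+\sum_{n\ge1}a_nq^n$ with complex coefficients is either of the form $q^{-1}+aq$, or has rational integer coefficients and is the Hauptmodul of a genus zero group containing some $\Gamma_0(N)$. This proves Norton's conjecture. We assume nothing about convergence, about the arithmetic nature of the coefficients, or about the replicates. More generally, we characterize the Hauptmoduln of all genus zero congruence groups by replication at the primes of one arithmetic progression.

## 1. Introduction

A formal series $f(q)=q^{-1}+\sum_{n\ge1}a_nq^n$ is called *normalized*. Its Grunsky coefficients $h_{m,n}=h_{n,m}$ are defined by

$$
\Phi(x,y):=\frac{f(x)-f(y)}{x^{-1}-y^{-1}}=1-\sum_{m,n\ge1}a_{m+n-1}x^my^n=\exp\Big(-\sum_{m,n\ge1}h_{m,n}x^my^n\Big).
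$$

Following Norton [No], $f$ is *replicable* if $h_{m,n}$ depends only on $\gcd(m,n)$ and $mn$. Equivalently, there are normalized series $f^{(a)}$, the *replicates* of $f$, such that

$$
\sum_{ad=n}\ \sum_{0\le b<d}f^{(a)}\Big(\frac{a\tau+b}{d}\Big)
$$

is a polynomial in $f=f^{(1)}$ for every $n$. Here $q=e^{2\pi i\tau}$. These are the replication formulae of monstrous moonshine [CoN, Bo].

Ganter [Gt] expressed these formulae through power operations in Tate $K$-theory, as the identity

$$
F(t)-F(q)=t^{-1}\Lambda^{Tate}_{-t}(F(q)), \tag{1}
$$

and remarked that replicability "remains mysterious". We determine all replicable series.

The series $q^{-1}+aq$ are replicable, and are called *modular fictions*. By a *congruence group* we mean a discrete subgroup $\Gamma\subset SL_2(\mathbb R)$ that contains some $\Gamma(N)$ and whose stabilizer of $\infty$ is $\pm\left(\begin{smallmatrix}1&\mathbb Z\\0&1\end{smallmatrix}\right)$. It has *moonshine type* if it contains some $\Gamma_0(N)$. A normalized series is the *Hauptmodul* of $\Gamma$ if it converges on the upper half-plane $\mathbb H$ and induces an isomorphism from the compactification of $\Gamma\backslash\mathbb H$ to $\mathbb P^1$.

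**Norton's conjecture** ([No]; see [CuN] and [Gn, §3.3]). *A replicable series with rational integer coefficients is a modular fiction or the Hauptmodul of a group of moonshine type.*

### Previous results

Cummins and Norton [CuN] proved the converse: Hauptmoduln of moonshine type with rational coefficients are replicable. By Cummins's classification [Cu] there are exactly 616 of these (see [Gn, §2.2]).

The known results toward the conjecture itself all need extra hypotheses.

- Martin [Ma] proved modular invariance for completely replicable functions that have $j-744$ among their replicates.
- Cummins and Gannon [CG] treated series satisfying modular equations of all orders $n\equiv1\pmod K$. Such a series is a Hauptmodul of moonshine type if it has a Möbius symmetry other than a translation. If it has none and its coefficients are algebraic integers, it is a fiction. By work of Kozlov (see [Ko] and [CG, §8]), this applies to completely replicable series of finite order.
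- Carnahan [Ca] proved the corresponding dichotomy for replicable series with algebraic integer coefficients whose sequence of replicates is periodic.

The conjecture is recorded as open in [Gn, §3.3] and, in September 2026, by Saber and Sebbar [SS]. The difficulty is that replicability gives no evident relation between $f^{(p)}$ and $f$, and hence no modular equation from which to start.

### New results

**Theorem A.** *Let $f$ be a replicable formal series with complex coefficients. Then either $f=q^{-1}+aq$, or $f$ has rational integer coefficients and is the Hauptmodul of a group of moonshine type.*

Together with [CuN] and [Cu], this shows that the replicable series over $\mathbb C$ form one line and 616 further points. The proof of Theorem A uses neither of those results.

For a prime $p$, call $f$ *$p$-replicable* if

$$
h_{p^im,\,p^jn}=h_{p^jm,\,p^in}\qquad\text{for all } i,j\ge0 \text{ and } p\nmid mn .
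$$

A series is replicable exactly when it is $p$-replicable for every $p$. So Theorem A follows from the case $K=1$ of the next theorem.

**Theorem B.** *Let $f$ be a normalized formal series over $\mathbb C$ that is not a fiction.*

1. *Suppose $f$ is $p$-replicable for all but finitely many primes $p\equiv1\pmod K$. Then $f$ is the Hauptmodul of a congruence group containing $\Gamma_0(N)\cap\Gamma_1(K)$ for some $N$, and its coefficients lie in $\mathbb Z[e^{2\pi i/K}]$.*
2. *Conversely, if $f$ is the Hauptmodul of a congruence group, there is a $K$ such that $f$ is $p$-replicable for all primes $p\equiv1\pmod K$.*

For $F=q^{-1}+\sum V_nq^n$, identity (1) reads

$$
F(t)-F(q)=(t^{-1}-q^{-1})\prod_{m,n\ge1}\Lambda_{-t^mq^n}(V_{mn}).
$$

This makes sense for coefficients $V_n$ in any $\lambda$-ring.

**Corollary C.** *Let $F$ satisfy (1) over a $\lambda$-ring $R$. Every ring homomorphism $R\to\mathbb C$ sends $F$ to a fiction or to an integral Hauptmodul of moonshine type. If $R$ is the representation ring of a compact Lie group $G$, then every $V_n$ with $n\ge2$ is inflated from the finite group $\pi_0G$.*

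### Outline

The proof of Theorem B(1) has five steps.

1. Using abstract derivations of $\mathbb C((q))$, we show that $f(q)$ and $f(q^d)$ are algebraically dependent for some $d\ge2$ (§3).
2. We deduce that $f$ converges on the punctured unit disc, both over $\mathbb C$ and $\ell$-adically (§4).
3. An $\ell$-adic estimate shows that the coefficients are algebraic integers (§5).
4. Every component of the curve $f(\sigma)=f(\tau)$ in $\mathbb H^2$ has a continuous symmetry, and is therefore the graph of a Möbius transformation (§6).
5. If these transformations are not all translations, they form a congruence group (§7). Integrality excludes the other case (§8).

The plan of turning coincidences $f(\sigma)=f(\tau)$ into global symmetries, and of excluding the injective case by integrality, is due to Cummins and Gannon [CG], who carry it out with modular equations. Reading a Hecke symmetry as a constraint on a divisor is in the spirit of Heim and Murase [HM].

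## 2. Conventions

Write $e(z)=e^{2\pi iz}$ and $\theta=q\,d/dq$. Let $v_p$ be the $p$-adic valuation and $\mu_n$ the group of $n$th roots of unity.

The Faber polynomials $P_m$ of $f$ are defined by $-\log\big(x(f(x)-w)\big)=\sum_{m\ge1}P_m(w)x^m/m$. They are monic of degree $m$, with coefficients in $\mathbb Z[a_1,a_2,\dots]$. Putting $w=f(q)$ gives

$$
F_m(q):=\frac1mP_m(f(q))=\frac{q^{-m}}m+\sum_{n\ge1}h_{m,n}q^n. \tag{2}
$$

In particular $h_{1,n}=a_n$, and $P_m$ is the only polynomial with $P_m(f)=q^{-m}+O(q)$.

Fix $K\ge1$ and a set $\mathcal P$ consisting of all but finitely many primes $p\equiv1\pmod K$. Call $f$ **admissible** if it is not a fiction and is $p$-replicable for every $p\in\mathcal P$. By the prime number theorem for progressions, $\sum_{p\in\mathcal P}1/p=\infty$, and the ratio of consecutive elements of $\mathcal P$ tends to $1$.

Admissibility is preserved by isomorphisms of the coefficient field. Recall that $\mathbb C_\ell$, the completed algebraic closure of $\mathbb Q_\ell$, is isomorphic to $\mathbb C$ as an abstract field.

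## 3. An algebraic relation

**Proposition 3.1.** *Let $f$ be $p$-replicable. Suppose that $h_{p^im,p^jn}\ne0$ for some $i<j$ and some $m,n$ prime to $p$. Then $f(q)$ and $f(q^{p^{j-i}})$ are algebraically dependent over $\mathbb C$.*

*Proof.* Let $\delta$ be any $\mathbb C$-linear derivation of the field $\mathbb C((q))$, not necessarily continuous. By a *monomial* we mean $z=\omega q^c$, with $\omega$ a root of unity and $c\ge1$. For a monomial $z$, define $v(z)\in\mathbb C((q))$ by $\delta(f(z))=v(z)\,\theta(f(z))$. Since $F_m$ is a polynomial in $f$,

$$
\delta(F_m(z))=v(z)\,\theta(F_m(z))\qquad\text{for all }m. \tag{3}
$$

Define a function on roots of unity by

$$
\epsilon_j=p^{-j}\mathbf 1_{\mu_{p^j}}-p^{-j-1}\mathbf 1_{\mu_{p^{j+1}}}.
$$

Then $\sum_\zeta\epsilon_j(\zeta)\zeta^n$ is $1$ if $v_p(n)=j$ and is $0$ otherwise.

For now let $i<j$ be arbitrary, and put $d=p^{j-i}$. For $p\nmid m$, formula (2) and $p$-replicability give

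$$
\sum_\zeta\epsilon_j(\zeta)F_{p^im}(\zeta z)=\sum_{p\nmid n}h_{p^im,p^jn}\,z^{p^jn}=\sum_\zeta\epsilon_i(\zeta)F_{p^jm}(\zeta z^d). \tag{4}
$$

The polar terms disappear because $i\ne j$.

The two outer sums in (4) are finite, so we may apply $\delta$ to them term by term. Use (3) and $\theta(F_k(z))=-cz^{-k}+O(q)$. This gives

$$
A_mz^{-p^im}-dB\,z^{-dp^jm}=O(q^{-C}), \tag{5}
$$

where $C$ is independent of $m$ and

$$
A_m=\sum_\zeta\epsilon_j(\zeta)v(\zeta z)\zeta^{-p^im},\qquad B=\sum_\zeta\epsilon_i(\zeta)v(\zeta z^d).
$$

In the formula for $B$ we used that $\zeta^{p^j}=1$ on the support of $\epsilon_i$.

The Laurent series $A_m$ depends only on $m$ modulo $p^{j+1}$, and $B$ does not depend on $m$. Let $m\to\infty$ in a residue class and compare orders of poles in (5). Since $dp^j>p^i$, we get first $B=0$ and then $A_m=0$.

Now fix $j$ and let $i<j$ vary. We have shown that

$$
\sum_{\zeta\in\mu_{p^{j+1}}}\epsilon_j(\zeta)v(\zeta z)\zeta^{-k}=0\qquad\text{whenever }p^j\nmid k .
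$$

By Fourier inversion, $\epsilon_j(\zeta)v(\zeta z)$ is constant on $\mu_{p^j}$. The function $\epsilon_j$ is a nonzero constant there. As $j$ is arbitrary, $v(\zeta z)=v(z)$ for every monomial $z$ and every root of unity $\zeta$ of $p$-power order.

Finally take $i,j,m$ as in the hypothesis, and take $z=q$. The common value $g$ of (4) is then nonconstant. Its two outer expressions give

$$
v(q)\,\theta g=\delta g=v(q^d)\,\theta g .
$$

So $v(q)=v(q^d)$ for every $\delta$. If $f(q)$ and $f(q^d)$ were algebraically independent, we could extend them to a transcendence basis and find a derivation with $\delta(f(q))=1$ and $\delta(f(q^d))=0$. This is a contradiction. ∎

**Corollary 3.2.** *If $f$ is admissible, then $f(q)$ and $f(q^d)$ are algebraically dependent for some $d\ge2$.*

*Proof.* For replicable $f$ this is immediate: choose $n\ge2$ with $h_{1,n}=a_n\ne0$, and a prime dividing $n$.

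In general, suppose that Proposition 3.1 applies to no $p\in\mathcal P$. Then for each $p\in\mathcal P$ we have $h_{p,n}=0$ whenever $p\nmid n$. So $P_p(f(q))=g_p(q^p)$ for a normalized series $g_p$.

Let $p<p'$ lie in $\mathcal P$. Uniqueness of Faber polynomials gives

$$
P_{pp'}=A\circ P_p=B\circ P_{p'},
$$

where $A$ and $B$ are the Faber polynomials of $g_p$ and $g_{p'}$ of degrees $p'$ and $p$.

We apply Ritt's second theorem [Ri]. It says that in such a double decomposition with coprime degrees, the two inner polynomials are, up to order and linear changes of source and target, either two Chebyshev polynomials or a pair $X^n$, $X^sh(X^n)$. In both cases the one of smaller degree is linearly equivalent to a power or to a Chebyshev polynomial.

Since $P_p$ is monic and has no term $X^{p-1}$, it follows that $P_p=D_p(X,a)+\text{const}$ for some $a\in\mathbb C$. Here $D_p$ is the Dickson polynomial, defined by $D_p(q^{-1}+aq,a)=q^{-p}+a^pq^p$.

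Put $f_0=q^{-1}+aq$. Then $D_p(f,a)-D_p(f_0,a)=O(1)$. This difference equals $(f-f_0)(pq^{1-p}+\cdots)$, so $a_n=0$ for $2\le n\le p-2$. Letting $p\to\infty$ shows that $f$ is a fiction, a contradiction. ∎

## 4. Convergence

**Proposition 4.1.** *Let $\Omega$ be $\mathbb C$ or $\mathbb C_\ell$. An admissible series over $\Omega$ converges for $0<|q|<1$.*

*Proof.* Take $d$ from Corollary 3.2, and let $\rho$ be the radius of convergence of $\sum a_nq^n$.

**Step 1: $\rho>0$.** This is Böttcher's classical argument. Let $u=1/f=q+\cdots$, and let $\beta$ be its compositional inverse. Put

$$
\phi(t)=u(\beta(t)^d)=t^d+\cdots .
$$

The power series $\phi$ is algebraic over $\Omega(t)$, so it converges near $0$.

Put $b=\log(\beta(t)/t)$ and $c=\log(\phi(t)/t^d)$. The equation $\beta\circ\phi=\beta^d$ becomes $d\cdot b=c+b\circ\phi$. Hence, as formal series,

$$
b=\sum_{k\ge0}d^{-k-1}\,c\circ\phi^{\circ k}.
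$$

Use the norm $\|\sum g_nt^n\|=\sum|g_n|\varepsilon^n$. For sufficiently small $\varepsilon<1/2$, every $g$ with $g(0)=0$ and $\|g\|\le\varepsilon$ satisfies $\|\phi\circ g\|\le2\|g\|^2$ and $\|c\circ g\|\le C\|g\|$. Thus $\|\phi^{\circ k}\|\le\frac12(2\varepsilon)^{2^k}$, and the sum for $b$ converges in norm. So $\beta$, $u$ and $qf$ converge near $0$.

Suppose from now on that $\rho<1$. Choose $R$ with $\rho<R<\sqrt\rho$, and then $r$ with $R^2<r<\rho$.

**Step 2: most coefficients are small.** For small $\varepsilon<1$ we have $\sum|a_{m+n-1}|\varepsilon^mr^n\le\frac12$. Expanding $-\log\Phi$ and using $|1/k|\le k$ gives

$$
|h_{m,n}|\le2\varepsilon^{-m}r^{-n}.
$$

Let $E$ be the set of positive integers that are prime powers or have no prime factor in $\mathcal P$. It has density zero, because $\sum_{p\in\mathcal P}1/p=\infty$.

If $n\notin E$, write $n=p^kn'$ with $p\in\mathcal P$, $k\ge1$, $n'>1$ and $p\nmid n'$. Then $a_n=h_{p^k,n'}=h_{n',p^k}$. The smaller index is at most $\sqrt n$ and the larger is at most $n/2$. So $|a_n|\le2\varepsilon^{-\sqrt n}r^{-n/2}$, and there is a constant $C_0\ge1$ with

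$$
|a_n|R^n\le C_0\qquad(n\notin E). \tag{6}
$$

**Step 3: a linear recurrence.** Let $\mathcal A\subset\Omega((q))$ be the ring of Laurent series with radius of convergence greater than $R$, and let $\mathcal K$ be its fraction field. Both are stable under $\theta$. The series $f(q^d)$ has radius $\rho^{1/d}>R$, so $f$ is algebraic over $\mathcal K$.

Let $V$ be the $\Omega$-span of the conjugates of $f$ over $\mathcal K$ in the field of Puiseux series. Choose a basis $y_1,\dots,y_s$ of $V$ with distinct leading exponents $e_1,\dots,e_s\in\mathbb Q$. With Wronskians taken with respect to $\theta$, the operator

$$
y\longmapsto W(y_1,\dots,y_s,y)/W(y_1,\dots,y_s)
$$

has order $s$ and annihilates $V$. Its coefficients lie in $\mathcal K$, since the Galois group commutes with $\theta$ and acts linearly on $V$.

Clear denominators and multiply by a power of $q$. We obtain an operator annihilating $V$, with coefficients in $\mathcal A$, of the form

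$$
\sum_{j\ge0}q^jQ_j(\theta),\qquad Q_j\in\Omega[X],\quad\deg Q_j\le s,\quad Q_0\ne0 .
$$

Each $e_i$ is a root of $Q_0$. After scaling we therefore have $Q_0=\prod_i(X-e_i)$. With $a_{-1}=1$ and $a_0=0$,

$$
Q_0(n)a_n=-\sum_{j=1}^{n+1}Q_j(n-j)a_{n-j}. \tag{7}
$$

**Step 4: all coefficients are small.** Let $M_n$ be the maximum of $C_0$ and the numbers $|a_k|R^k$ with $k\le n$. By (6), $M_n=M_{n-1}$ for $n\notin E$.

Let $D$ be a common denominator of the $e_i$, and fix $n_0>2\max|e_i|$. For $n>n_0$ put

$$
\omega(n)=1\ \text{ if }\Omega=\mathbb C,\qquad \omega(n)=\prod_i|D(n-e_i)|^{-1}\ge1\ \text{ if }\Omega=\mathbb C_\ell .
$$

The sum $\sum_{j=1}^{n+1}|Q_j(n-j)|R^j$ is $O(n^s)$ in the first case and $O(1)$ in the second. So (7) gives $M_n\le C\omega(n)M_{n-1}$ for $n>n_0$, with a constant $C\ge1$. Hence

$$
\log M_X\le O(1)+\sum_{n\in E,\ n_0<n\le X}\big(\log C+\log\omega(n)\big). \tag{8}
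$$

We claim that the right side is $o(X)$. Over $\mathbb C$ this holds because $E$ has density zero. Over $\mathbb C_\ell$, fix $i$. The numbers $D(n-e_i)$ in question are distinct positive integers at most $2DX$, so at most $2DX\ell^{-k}$ of them are divisible by $\ell^k$. For every $k_0$ it follows that

$$
\sum_{n\in E,\ n_0<n\le X}v_\ell\big(D(n-e_i)\big)\le k_0\,\#(E\cap[1,X])+2DX\,2^{-k_0}.
$$

Divide by $X$, let $X\to\infty$, and then let $k_0\to\infty$. This proves the claim.

Thus $|a_n|R^n\le e^{o(n)}$, which contradicts $R>\rho$. ∎

## 5. Integrality

**Proposition 5.1.** *The coefficients of an admissible series over $\mathbb C$ are algebraic integers.*

*Proof.* If a complex number is not an algebraic integer, then for some prime $\ell$ an isomorphism $\mathbb C\to\mathbb C_\ell$ sends it to an element of absolute value greater than $1$. So let $f$ be admissible over $\mathbb C_\ell$, and suppose that some $|a_n|>1$. We derive a contradiction.

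**Step 1: choice of a radius.** By Proposition 4.1, $M=\max_{n\ge1}|a_n|r^n$ exists for each $0<r<1$. For $r$ close to $1$ we have $Mr>1$. By avoiding countably many values, we can choose such an $r$ for which the maximum is attained at a single index $\nu$, and

$$
M\ne r^{-\nu}.
$$

Let $\mathcal B$ be the Banach algebra of series $\sum_{n\in\mathbb Z}c_ny^n$ with $|c_n|r^n\to0$ as $|n|\to\infty$, normed by $\max|c_n|r^n$. In $\mathcal B[[x]]$ we have

$$
\Phi=1-\sum_{m\ge1}g_mx^m,\qquad g_m=\sum_{n\ge1}a_{m+n-1}y^n,\qquad\|g_m\|\le Mr^{1-m}.
$$

Also $\|g_1-a_\nu y^\nu\|<M$. So $g_1$ is a unit and $\|g_1^{-1}\|=M^{-1}$.

**Step 2: the smallest zero of $\Phi$.** The map

$$
\xi\longmapsto g_1^{-1}\Big(1-\sum_{m\ge2}g_m\xi^m\Big)
$$

preserves the ball $\|\xi\|\le M^{-1}$ and has Lipschitz constant at most $(Mr)^{-1}<1$ there. Its fixed point $\xi$ satisfies $\Phi(\xi,y)=0$ and $\|g_1\xi-1\|<1$. We can therefore write

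$$
\psi:=\xi^{-1}=cy^\nu(1+u),\qquad c\in\mathbb C_\ell,\quad |c|r^\nu=M,\quad u=\sum_{j\ne0}u_jy^j,\quad\|u\|<1 .
$$

We claim that $u\neq0$. Since $\|\xi\|<r$, the equation $\Phi(\xi,y)=0$ gives $f(\xi)=f(y)$ in $\mathcal B$. If $u=0$, this reads

$$
cy^\nu+\sum_{n\ge1}a_nc^{-n}y^{-\nu n}=y^{-1}+\sum_{n\ge1}a_ny^n .
$$

The term $y^{-1}$ forces $\nu=1$. The positive powers then show that $f$ is a fiction. This proves the claim.

Write $\Phi=(1-\psi x)U$ with $U=\sum_{k\ge0}U_kx^k$ and $U_0=1$. Using $\sum_mg_m\psi^{-m}=1$, we find

$$
U_k=\psi^k-\sum_{m=1}^kg_m\psi^{k-m}=\sum_{m>k}g_m\psi^{k-m}.
$$

Hence $\|U_k\|\le r^{-k}$. The coefficients of $x\partial_xU/U$ then satisfy the same bounds. Taking the logarithmic derivative of $\Phi$ in $x$ gives

$$
\Big\|m\sum_{n\ge1}h_{m,n}y^n-\psi^m\Big\|\le r^{-m}. \tag{9}
$$

**Step 3: the size of $h_{m,n}$.** Put $s=\log M$ and $t=-\log r$. Then $s>t>0$ and $s\ne\nu t$. By (9),

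$$
\log|h_{m,n}|\le ms+nt\qquad(\ell\nmid m). \tag{10}
$$

Choose $j\ne0$ with $|u_j|r^j=\|u\|$. We have $\|(1+u)^m-1-mu\|\le\|u\|^2$. So for $\ell\nmid m$, the term in $y^{\nu m+j}$ of $\psi^m$ has norm exactly $M^m\|u\|$. For large $m$ this exceeds $r^{-m}$, and (9) gives

$$
\log|h_{m,n}|=ms+nt+\log\|u\|\qquad(n=\nu m+j,\ \ \ell\nmid m,\ \ m\text{ large}). \tag{11}
$$

**Step 4: replication.** The function $\lambda\mapsto\lambda s+\nu t/\lambda$ has nonzero derivative at $\lambda=1$. Ratios of large primes in $\mathcal P$ approach $1$ from both sides. So there are distinct $p,p'\in\mathcal P$, not dividing $\ell\nu j$, such that $\lambda=p'/p$ satisfies

$$
\lambda s+\nu t/\lambda<s+\nu t. \tag{12}
$$

By the Chinese remainder theorem there are arbitrarily large $m$ with $\ell\nmid m$, $v_p(m)=1$ and $v_{p'}(n)=1$, where $n=\nu m+j$. For these $m$ we have $p\nmid n$ and $p'\nmid m$. Replication at $p$ and at $p'$ gives $h_{m,n}=h_{\lambda m,\,n/\lambda}$. By (10) and (11),

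$$
ms+nt+\log\|u\|\le\lambda ms+nt/\lambda .
$$

Dividing by $m$ and letting $m\to\infty$ contradicts (12). ∎

## 6. The curve $f(\sigma)=f(\tau)$

Let $f$ be admissible over $\mathbb C$. By Proposition 4.1, we may regard $f$ as a holomorphic function on $\mathbb H$. Likewise, putting $x=e(\sigma)$ and $y=e(\tau)$, we regard $\Phi$ as a $\mathbb Z^2$-periodic holomorphic function of $z=(\sigma,\tau)\in\mathbb H^2$.

Let $Z\subset\mathbb H^2$ be the zero set of $\Phi$. Then $f(\sigma)=f(\tau)$ holds exactly when $z\in Z$ or $\sigma-\tau\in\mathbb Z$. The irreducible components of $Z$ are closed analytic curves, and only finitely many meet any compact set.

For an irreducible curve $C\subset\mathbb H^2$, let $\operatorname{ord}C\ge0$ be the order of vanishing of $\Phi$ along $C$. For $\lambda>0$ put $A_\lambda(\sigma,\tau)=(\lambda\sigma,\tau/\lambda)$.

### An identity of divisors

Let $p\in\mathcal P$, and let $p'$ be either $1$ or another prime in $\mathcal P$. Consider the subsets of $\mathbb Z^2$

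$$
I=\{(pm,p'n):\gcd(mn,pp')=1\},\qquad I'=\{(p'm,pn):\gcd(mn,pp')=1\}.
$$

They are periodic modulo $Q=(pp')^2$. With $\mathcal T=(Q^{-1}\mathbb Z/\mathbb Z)^2$, expand their indicator functions as

$$
\mathbf 1_I(k)=\sum_{t\in\mathcal T}w(t)e(k\cdot t),\qquad\mathbf 1_{I'}(k)=\sum_{t\in\mathcal T}w'(t)e(k\cdot t).
$$

Both sets are stable under multiplication by units modulo $Q$, so $w$ and $w'$ take rational values. The number $w(0)$ is the density of $I$, so it is positive.

**Lemma 6.1.** *For every irreducible curve $C\subset\mathbb H^2$,*

$$
\sum_{t\in\mathcal T}w(t)\operatorname{ord}(C+t)=\sum_{t\in\mathcal T}w'(t)\operatorname{ord}(A_{p/p'}C+t). \tag{13}
$$

*Proof.* The series $H(z)=\sum h_{m,n}e(m\sigma+n\tau)=-\log\Phi(z)$ converges when both imaginary parts are large. We have $h_{pm,p'n}=h_{p'm,pn}$ for $\gcd(mn,pp')=1$. These identities say that

$$
\sum_tw(t)H(z+t)=\sum_tw'(t)H(A_{p/p'}z+t).
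$$

Let $D$ be a common denominator of the weights. Exponentiating gives

$$
\prod_t\Phi(z+t)^{Dw(t)}=\prod_t\Phi(A_{p/p'}z+t)^{Dw'(t)}.
$$

Both sides are meromorphic on $\mathbb H^2$, so they agree everywhere. Take orders along $C$. ∎

### The components of $Z$

Let $\mathcal S$ be the Lie group of maps $z\mapsto A_\lambda z+t$ with $\lambda>0$ and $t\in\mathbb R^2$. It acts on $\mathbb H^2$.

**Lemma 6.2.** *Let $C$ be a component of $Z$, and let $\mathcal S'$ be a closed subgroup of $\mathcal S$. Suppose that a compact subset of $\mathcal S'$ contains infinitely many $g$ with $gC\subset Z$. Then $C$ is invariant under a nontrivial one-parameter subgroup of $\mathcal S'$.*

*Proof.* These curves $gC$ are components of $Z$ meeting a fixed compact set, so infinitely many of them coincide. The stabilizer of $C$ in $\mathcal S'$ therefore has infinitely many elements in a compact set. It is a closed subgroup that is not discrete, so it has positive dimension. ∎

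**Lemma 6.3.** *No component $C$ of $Z$ is invariant under a nontrivial one-parameter group of real translations. Consequently the set $\{t\in\mathbb R^2/\mathbb Z^2:C+t\subset Z\}$ is finite.*

*Proof.* Suppose that $C$ is invariant under $\mathbb R(v_1,v_2)$ with $(v_1,v_2)\neq0$, and let $(\sigma_0,\tau_0)\in C$. Then

$$
f(\sigma_0+v_1s)=f(\tau_0+v_2s)\qquad(s\in\mathbb R).
$$

Since $f$ is nonconstant, $v_1v_2\ne0$, and we may assume $v_1>0$. Both sides are absolutely convergent trigonometric series in $s$, so they have the same frequencies and coefficients. In particular $v_1\Sigma=v_2\Sigma$, where $\Sigma=\{-1\}\cup\{n\ge1:a_n\ne0\}$.

If $v_2>0$, the unique negative frequency gives $v_1=v_2$ and $e(\sigma_0)=e(\tau_0)$. Then the holomorphic function $\Phi(x,x)$ on the unit disc vanishes on a circle. This is impossible, since its value at $0$ is $1$.

If $v_2<0$, then $v_2\Sigma$ has exactly one positive element. So $\Sigma=\{-1,n\}$ with $nv_1=-v_2$ and $nv_2=-v_1$. Thus $n=1$ and $f$ is a fiction, a contradiction.

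The last assertion follows from Lemma 6.2 with $\mathcal S'=\mathbb R^2$. ∎

**Proposition 6.4.** *Every component of $Z$ has the form*

$$
C_\kappa(\alpha,\beta)=\{(\sigma,\tau)\in\mathbb H^2:(\sigma-\alpha)(\tau-\beta)=-\kappa\},\qquad\alpha,\beta\in\mathbb R,\quad\kappa>0,
$$

*and $\Phi$ vanishes along it to order one.*

*Proof.* Let $C$ be a component. Take distinct $p,p'\in\mathcal P$ larger than the orders of all torsion points in the finite set of Lemma 6.3. The only $t\in\mathcal T$ with $C+t\subset Z$ is then $t=0$. So the left side of (13) equals $w(0)\operatorname{ord}C>0$. Hence

$$
A_{p/p'}C+t\subset Z\qquad\text{for some }t\in[0,1]^2 .
$$

Infinitely many of the ratios $p/p'$ lie in $[1,2]$. By Lemma 6.2, $C$ is invariant under a nontrivial one-parameter subgroup of $\mathcal S$. By Lemma 6.3, this subgroup does not consist of translations. It therefore has the form

$$
(\sigma,\tau)\longmapsto\big(\alpha+\lambda(\sigma-\alpha),\ \beta+\lambda^{-1}(\tau-\beta)\big),\qquad\lambda>0,
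$$

with $\alpha,\beta$ real.

The function $(\sigma-\alpha)(\tau-\beta)$ is constant on each orbit. An orbit in $C$ is a real arc, so the function is constant on the irreducible curve $C$. Call its value $-\kappa$. So far we know only that $\kappa\in\mathbb C^\times$.

Put $\gamma\tau=\alpha-\kappa/(\tau-\beta)$. Then $\gamma^{-1}\mathbb H$ is the half-plane $\beta+\kappa\mathbb H$. The set $W=\mathbb H\cap\gamma^{-1}\mathbb H$ is a nonempty open sector with vertex $\beta$. The curve $\{(\gamma\tau,\tau):\tau\in W\}$ is irreducible and contains $C$, so it equals $C$. Thus $f=f\circ\gamma$ on $W$.

Suppose that $\kappa$ is not real. Then $\gamma^{-1}\mathbb H$ contains a closed square $[n,n+1]+i[0,1]$, and $f\circ\gamma$ is bounded on this square. By periodicity, $f$ is bounded on the strip $0<\operatorname{Im}\tau\le1$. But as $\tau\to\beta$ along a ray in $W$, we have $\operatorname{Im}\gamma\tau\to\infty$, so $f(\tau)=f(\gamma\tau)\to\infty$. This contradiction shows that $\kappa$ is real. It is positive because $W\ne\emptyset$.

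Finally, $\partial_\sigma(f(\sigma)-f(\tau))=f'(\sigma)$ does not vanish identically on $C$. So $\operatorname{ord}C=1$. ∎

## 7. The symmetry group

Keep the notation of §6, and let

$$
\Gamma=\{\gamma\in SL_2(\mathbb R):f\circ\gamma=f\},\qquad T=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
$$

The symmetry group of any nonconstant holomorphic function on $\mathbb H$ is discrete. Indeed it is closed, and the function cannot be constant along the orbits of a one-parameter subgroup. Since $f=q^{-1}+O(q)$, the stabilizer of $\infty$ in $\Gamma$ is $\pm\langle T\rangle$.

If $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb R)$ has $c\ne0$, its graph $\{\sigma=\gamma\tau\}$ is $C_\kappa(\alpha,\beta)$ with

$$
\alpha=a/c,\qquad\beta=-d/c,\qquad\kappa=c^{-2}.
$$

Such a $\gamma$ lies in $\Gamma$ exactly when its graph lies in $Z$. By Proposition 6.4,

$$
f(\sigma)=f(\tau)\iff\sigma\in\Gamma\tau. \tag{14}
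$$

For $\kappa>0$ put

$$
S_\kappa=\{(\alpha,\beta)\in(\mathbb R/\mathbb Z)^2:C_\kappa(\alpha,\beta)\subset Z\}.
$$

This set is finite by Lemma 6.3.

**Lemma 7.1.** *The set $S_\kappa$ lies in $(\mathbb Q/\mathbb Z)^2$. For all sufficiently large $p\in\mathcal P$, it is stable under $(\alpha,\beta)\mapsto(p\alpha,p^{-1}\beta)$, where $p^{-1}$ is taken modulo a common denominator of $S_\kappa$.*

*Proof.* Let $\chi$ be the indicator function of the preimage of $S_\kappa$ in $\mathbb R^2$. The group $\mathcal S$ preserves $\kappa$ and acts on the parameters $(\alpha,\beta)$ by its action on $\mathbb R^2$. So (13), with $p'=1$, gives

$$
\sum_tw(t)\chi(\xi+t)=\sum_tw'(t)\chi(A_p\xi+t)\qquad(\xi\in\mathbb R^2).
$$

Both sides are periodic under $L=\mathbb Z\times p\mathbb Z$ and have finite support modulo $L$.

Let $p\nmid mn$. Multiply by $e(-(pm,n)\cdot\xi)=e(-(m,pn)\cdot A_p\xi)$ and sum over $\xi\in\mathbb R^2/L$. Both $L$ and $A_pL$ have index $p$ in $\mathbb Z^2$, and $\mathbf 1_I(pm,n)=\mathbf 1_{I'}(m,pn)=1$. After complex conjugation we obtain

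$$
\sum_{(\alpha,\beta)\in S_\kappa}e(mp\alpha+n\beta)=\sum_{(\alpha,\beta)\in S_\kappa}e(m\alpha+np\beta).
$$

Take $p>2\,\#S_\kappa$. By Lagrange interpolation, the characters $e(m\xi_1+n\xi_2)$ with $1\le m,n\le p-1$ span the functions on any set of at most $p-1$ points of the torus. Hence there is an equality of multisets

$$
\{(p\alpha,\beta):(\alpha,\beta)\in S_\kappa\}=\{(\alpha,p\beta):(\alpha,\beta)\in S_\kappa\}.
$$

Multiplication by $p$ therefore preserves the finite set of first coordinates and the finite set of second coordinates. So all coordinates are torsion. The same equality gives the second assertion once $p$ is prime to their denominators. ∎

**Proposition 7.2.** *Suppose that the admissible series $f$ is not injective on $0<|q|<1$. Then $\Gamma\supset\Gamma_0(N)\cap\Gamma_1(K)$ for some multiple $N$ of $K$, and $f$ is the Hauptmodul of $\Gamma$.*

*Proof.* By (14), $\Gamma$ contains an element $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c\ne0$. It then contains

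$$
\gamma T^{-n}\gamma^{-1}=\begin{pmatrix}1+nac&-na^2\\nc^2&1-nac\end{pmatrix}.
$$

Apply Lemma 7.1 to $\gamma$ and to this matrix with $n=1$. It shows that $a/c$ and $a/c+c^{-2}$ are rational. So $c^2$, $ac$ and $a^2$ are rational. For a suitable $n>0$ the displayed matrix lies in $\Gamma(K)$. Let $N>0$ be its lower left entry.

*Claim.* If $\Gamma$ contains one element of $\Gamma_1(K)$ with a given nonzero lower left entry, then it contains all of them.

To prove this, let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma\cap\Gamma_1(K)$ and $\left(\begin{smallmatrix}a'&b'\\c&d'\end{smallmatrix}\right)\in\Gamma_1(K)$, with $c\ne0$. The number $a'd$ is a unit modulo $c$ and is $1$ modulo $K$, and $K\mid c$. By Dirichlet's theorem there are arbitrarily large $p\in\mathcal P$ with $p\equiv a'd\pmod c$. For these primes, $pa\equiv a'$ and $pd'\equiv d\pmod c$. Lemma 7.1 thus carries $(a/c,-d/c)\in S_{1/c^2}$ to $(a'/c,-d'/c)$. This proves the claim.

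By the claim, $\Gamma$ contains $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$, and hence $\left(\begin{smallmatrix}1&0\\kN&1\end{smallmatrix}\right)$ for every $k\in\mathbb Z$. By the claim again, it contains every element of $\Gamma_0(N)\cap\Gamma_1(K)$ with nonzero lower left entry. The remaining elements lie in $\pm\langle T\rangle$.

So $\Gamma$ is a congruence group, and $\Gamma\backslash\mathbb H$ is a compact Riemann surface with finitely many points removed. By (14), $f$ is injective on it. An injective holomorphic function has no essential singularity at a puncture. Hence $f$ extends to a map of degree one from the compactification to $\mathbb P^1$. ∎

## 8. Proofs of the theorems

For a $1$-periodic function $g$ on $\mathbb H$, put

$$
(\mathbf T_pg)(\tau)=g(p\tau)+\sum_{b=0}^{p-1}g\Big(\frac{\tau+b}p\Big).
$$

### Proof of Theorem B(1) and Theorem A

Let $f$ be admissible over $\mathbb C$.

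**Modularity.** Choose $n\ge2$ with $a_n\ne0$. By Proposition 5.1, $a_n$ is an algebraic integer. So $|\iota(a_n)|\ge1$ for some automorphism $\iota$ of $\mathbb C$. The conjugate series $f^\iota$ is admissible, and it converges on $0<|q|<1$ by Proposition 4.1.

Gronwall's area theorem says that an injective function $q^{-1}+\sum b_nq^n$ on the punctured unit disc satisfies $\sum n|b_n|^2\le1$. So $f^\iota$ is not injective. By Proposition 7.2, it is a modular function for some $\Gamma_1(N')$.

Let $\Delta$ be the discriminant cusp form. For large $k$, the product $f^\iota\Delta^k$ lies in $S_{12k}(\Gamma_1(N'))$. This space has a basis with rational Fourier coefficients [Sh, Theorem 3.52], so it also contains $f\Delta^k$. Thus $f$ is invariant under $\Gamma_1(N')$, and so $f$ itself is not injective on the punctured disc.

By Proposition 7.2, $f$ is the Hauptmodul of a congruence group containing $\Gamma_0(N)\cap\Gamma_1(K)$, for some multiple $N$ of $K$.

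**The field of coefficients.** Let $p\in\mathcal P$ with $p>N$. Since $p\equiv1\pmod K$, the diamond operator $\langle p\rangle$ of level $N$ fixes $f$. So $\mathbf T_pf$ is $p$ times the usual Hecke transform of $f$, and is invariant under $\Gamma_1(N)$. The same invariance holds for

$$
g=P_p(f)-\mathbf T_pf=p\sum_{n\ge1}(h_{p,n}-a_{pn})q^n-\sum_{n\ge1}a_nq^{pn}.
$$

We have $h_{p,n}=a_{pn}$ for $p\nmid n$. So $g$ is a power series in $q^p$, and it is invariant under both $\left(\begin{smallmatrix}1&1/p\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$.

Shimizu's lemma says that in a discrete group containing the translation by $h>0$, every nonzero lower left entry has absolute value at least $1/h$. Since $N<p$, the symmetry group of $g$ is not discrete. So $g$ is constant, and therefore zero.

Let $\overline{\mathbb Z}$ be the ring of algebraic integers. From $g=0$ we get $P_p(f)\equiv f(q^p)$ modulo $p\overline{\mathbb Z}$. Also $f^p\equiv q^{-p}+\sum a_n^pq^{pn}$. So, over $\overline{\mathbb Z}/p\overline{\mathbb Z}$, the difference $P_p(f)-f^p$ is a polynomial in $f$ that is $O(q)$. Such a polynomial is zero. Hence

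$$
a_n^p\equiv a_n\pmod{p\overline{\mathbb Z}}\qquad\text{for all }n .
$$

Fix $n$, and let $L$ be the Galois closure of $\mathbb Q(a_n)$. Every conjugate of $a_n$ satisfies the same congruence. For large $p$ these conjugates are distinct modulo each prime above $p$, so each Frobenius element at $p$ fixes them all. Thus all but finitely many primes $p\equiv1\pmod K$ split completely in $L$. By Chebotarev's theorem, $L\subset\mathbb Q(e^{2\pi i/K})$. So $a_n\in\mathbb Z[e^{2\pi i/K}]$.

This proves Theorem B(1). Taking $K=1$ gives Theorem A. ∎

### Proof of Theorem B(2)

Let $f$ be the Hauptmodul of a congruence group $\Gamma\supset\Gamma(N)$. Let $\gamma$ run through representatives of $SL_2(\mathbb Z)/\Gamma(N)$.

If $\gamma\infty\notin\Gamma\infty$, then $f\circ\gamma$ is bounded at $i\infty$. Otherwise $f(\gamma\tau)=f(r\tau+t)$ with $r>0$. Here $r$ and $t$ are rational, because $\Gamma$ preserves its set of cusps $\mathbb P^1(\mathbb Q)$. Also $rN\in\mathbb Z$, because $f\circ\gamma$ has period $N$. Let $K$ be a common multiple of $N$, of these integers $rN$, and of the denominators of these numbers $t$. Let $p\equiv1\pmod K$ be prime.

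The integer matrices of determinant $p$ that are congruent to the identity modulo $N$ form a set stable under conjugation by $SL_2(\mathbb Z)$. Its $\Gamma(N)$-cosets are represented by $\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&Nb\\0&p\end{smallmatrix}\right)$ for $0\le b<p$. Summing over them extends $\mathbf T_p$ to an operator on $\Gamma(N)$-invariant functions that commutes with $SL_2(\mathbb Z)$.

We claim that

$$
\mathbf T_pP_m(f)=P_{pm}(f)+pP_{m/p}(f), \tag{15}
$$

where terms with a nonintegral index are zero. At a cusp $\gamma\infty\notin\Gamma\infty$, both sides are bounded. At the other cusps, $P_m(f(\gamma\tau))=e(-m(r\tau+t))+O(1)$. Since $pt\equiv t\pmod 1$ and $p\nmid rN$, the two sides of (15) have the same principal part there. Their difference is therefore constant. It vanishes at $\infty$, which proves (15).

Comparing coefficients of $q^n$ in (15) gives

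$$
h_{pm,n}+p^{-1}h_{m/p,n}=h_{m,pn}+p^{-1}h_{m,n/p}.
$$

For $p\nmid mn$, induction on $i$ now yields

$$
h_{p^im,p^jn}=\sum_{k=0}^{\min(i,j)}p^{-k}\,h_{m,\,p^{i+j-2k}n}.
$$

This is symmetric in $i$ and $j$, so $f$ is $p$-replicable. ∎

### Proof of Corollary C

Let $\chi:R\to\mathbb C$ be a ring homomorphism, and let $\psi^k$ be the Adams operations. Apply $\chi$ to the product form of (1) and take logarithms. The Grunsky coefficients of $\chi(F)$ are

$$
h_{m,n}=\sum_{k\mid\gcd(m,n)}\frac1k\,\chi\big(\psi^kV_{mn/k^2}\big).
$$

So $\chi(F)$ is replicable, and Theorem A applies.

For the representation ring of $G$, take $\chi$ to be evaluation of characters at an element of $G$. For $n\ge2$, the character of $V_n$ is then integer valued. It is continuous, so it is constant on each component of $G$. Hence $V_n$ is inflated from $\pi_0G$. ∎
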